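\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\divi}{div}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title[Arithmetic volumes and definite quaternion multiplication]{The arithmetic volume of the moduli spaces of abelian varieties with definite quaternion multiplication}
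\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $S$ be a moduli space of polarized abelian varieties of dimension $2n\geq 6$ with multiplication by a definite quaternion algebra over $\Q$. It is a Shimura variety of type $\SO^*(2n)$, and for $n\geq 5$ it is non-compact and has no special divisors. We compute its arithmetic volume, and all arithmetic Chern numbers of its Hodge bundle, for every $n$, up to logarithms of primes. The formula involves the Riemann zeta function and the $L$-function of the discriminant. The latter enters through a formula for an arithmetic Euler class, which we prove for every degenerating family of such abelian varieties.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Arithmetic volumes}
The geometric volume of a Shimura variety is a product of special values of $L$-functions. Conjectures of Kramer, Kudla, and Maillot--R\"ossler \cite{mr1} predict that its arithmetic volume is governed by the logarithmic derivatives of the same $L$-functions. For non-compact varieties, this number is defined by the theory of Burgos, Kramer, and K\"uhn \cite{bkk}.

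The modular curve was treated by Bost and K\"uhn \cite{kuehn}, Hilbert modular surfaces by Bruinier, Burgos, and K\"uhn \cite{bbk}, and the moduli space of abelian surfaces by Jung and von Pippich \cite{jvp}. There are formulas in arbitrary dimension for orthogonal groups of signature $(n,2)$, due to H\"ormann \cite{hoermann}, and for unitary groups of signature $(n,1)$, due to Bruinier--Howard \cite{bh} and Guo \cite{guo}. Yuan \cite{yuan} treated Shimura curves. All these computations rely on special divisors, which most Shimura varieties do not possess.

A second method is the arithmetic Riemann--Roch theorem. With it, K\"ohler \cite{koehler} and Maillot--R\"ossler \cite{mr2} obtained relations for the arithmetic Chern character of the Hodge bundle of an abelian scheme without degeneration. However, the cohomology of the compact dual of a domain of type $\SO^*(2n)$ has one further relation, the vanishing of an Euler class, and the Chern character sees only its square. Thus neither method reaches this classical series. Over function fields, Feng, Yun, and Zhang \cite{fyz} have established volume formulas for moduli of shtukas for general groups.

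\subsection{Main result}
Let $V$ be a skew-Hermitian space of rank $n\geq3$ over a definite quaternion algebra $B$ over $\Q$, and let $\chi$ be the character, trivial or quadratic, of its discriminant. Let $S$ be an associated moduli space of abelian varieties, of any neat level. Its dimension is $d=n(n-1)/2$. For a Dirichlet character $\phi$ with $\phi(-1)=(-1)^l$, put
\[
\kappa_l(\phi):=\frac{L'(\phi,1-l)}{L(\phi,1-l)}+\frac12\sum_{i=1}^{l-1}\frac1i,
\]
and write $\kappa_l$ if $\phi$ is trivial. The symbol $\equiv$ denotes equality up to a $\Qb$-linear combination of logarithms of primes. We prove (see Main Theorem \ref{thm_main}) that
\[
\wh\vol(S)\equiv-(d+1)\vol(S)\Bigl(\kappa_n(\chi)+\sum_{k=1}^{n-1}w_k\,\kappa_{2k}\Bigr),
\]
with explicit rational numbers $w_k$ depending only on $n$ and $k$. For $n=3$ and $n=4$, the domain is a ball and a domain of orthogonal type, respectively. We know of no earlier computation for these spaces with $n\geq5$. For $n=5$, the formula reads
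\[
\wh\vol(S)\equiv-\tfrac13\vol(S)\bigl(44\kappa_2+19\kappa_4+33\kappa_5(\chi)+28\kappa_6+41\kappa_8\bigr).
\]
We do not determine the coefficients of the logarithms of primes, which depend on the choice of an integral model.

The formula comes from a statement about arbitrary families. The Hodge bundle of an abelian scheme of relative dimension $2n$ with multiplication by $B$ is the sum of two copies of a bundle $E$ of rank $n$. For every such family over a base $W$ of dimension $n-1$, compact or not, we show (see Theorem \ref{thm_families}) that
\[
\wh c_n(\ov E)\cdot W\equiv-\tfrac12\,\kappa_n(\chi)\;c_{n-1}(E)\cdot W .
\]
This is an analogue for the Euler class of the conjecture of Maillot and R\"ossler on Chern characters.

The proof has three steps. First, we show that a closely related height depends only on the homology class of $W$. This follows from the arithmetic Hodge index theorem, once the Hodge bundle has been made almost nef at all places. Next, after a totally real base change, we use isogenies to push the homology class of $W$ away from the boundary. Finally, we represent the limit class by compact cycles in special subvarieties, on which the Euler class either vanishes or becomes a Chern character.

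The first step uses Bost's slope method \cite{bost} and the Hodge--Tate lattices of Fargues and Pilloni--Stroh \cite{ps}. Norms coming from $p$-adic periods occur in the height computations of Colmez \cite{colmez} and Pila--Shankar--Tsimerman \cite{pst}, and Esnault--Harris \cite{eh} used the Hodge--Tate map to study Chern classes of flat automorphic bundles.

\subsection{Outline of the article}
Section 2 fixes the notation and states the theorem of Maillot and R\"ossler. Section 3 contains the positivity estimates, and Section 4 deduces the homological invariance (see Theorem \ref{thm_homological}). Section 5 replaces a degenerating family by a compact cycle (see Proposition \ref{prop_move}). In Section 6, we evaluate on compact cycles and prove the two formulas above.

\section{Background material}
This section introduces the moduli spaces and their arithmetic Chern numbers. Varieties are defined over $\Qb\subset\C$. Cycles and Chow groups have rational coefficients.

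\subsection{The moduli spaces}
Choose non-zero anticommuting pure quaternions $\qi,\qj\in B$, put $K:=\Q(\qi)$, and fix an embedding $K\subset\Qb$. Let $V$ be a left $B$-module of rank $n$ with a non-degenerate form satisfying $\langle ax,by\rangle=a\langle x,y\rangle\bar b$ and $\langle y,x\rangle=-\ov{\langle x,y\rangle}$. Then $\psi:=\Trd\langle\ ,\ \rangle$ is symplectic. The discriminant $\delta$ is $(-1)^n$ times the reduced norm of a Gram matrix, and $\chi$ is the character of $\Q(\sqrt\delta)$. Since $B$ is definite, $\chi(-1)=(-1)^n$.

Let $G$ be the neutral component of the isometry group of $V$. It is a form of $\SO_{2n}$. Isometries defined over a subfield of $\R$ have reduced norm $1$ and so lie in $G$. The $B$-linear complex structures on $V_\R$ polarized by $\psi$ form the domain $X=\SO^*(2n)/\mathrm U(n)$.

We need an auxiliary totally real abelian field $F$. The $B_F$-module $V_F:=V\otimes F$ carries the symplectic form $\psi_F:=\mathrm{Tr}_{F/\Q}\psi$. A \emph{family of type $V_F$} is an abelian scheme $A$ over a smooth connected quasi-projective variety $W$, with a $\Q$-polarization and an action of $B_F$ up to isogeny, such that $H_1(A_w(\C),\Q)\cong V_F$ as symplectic $B_F$-modules. For a neat congruence subgroup $\Gamma\subset G(F)$, the variety
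\[
S_F:=\Gamma\backslash\prod_{\sigma\colon F\to\R}X
\]
carries such a family. Conversely, a family together with an isomorphism $H_1(A_w(\C),\Q)\cong V_F$ defines a morphism from a finite \'etale cover of $W$ to $S_F$. We write $S:=S_\Q$.

\subsection{Hodge bundles}
We equip the Hodge bundle $\omega$ of a $\Q$-polarized abelian scheme with the \emph{Hodge metric} $\|\alpha\|^2:=(2\pi)^{-1}|\psi^\vee(\alpha,\bar\alpha)|$, where $\psi^\vee$ is the form on $H^1$ dual to the polarization. For principal polarizations, it induces on $\lambda:=\det\omega$ the Petersson metric of \cite{kuehn,jvp}.

After replacing $W$ by a generically finite cover, we may assume that it has a smooth projective compactification $\ov W$, with simple normal crossing boundary $D$, on which $A$ is isogenous to the pull-back of the semi-abelian scheme over a toroidal compactification $\ov{\mathcal A}$ of a Siegel variety \cite{fc}. Then $\omega$ extends to $\ov W$. The Hodge metric is Griffiths semipositive and log-singular \cite[\S6]{bkk}. If $\|\cdot\|_0$ is a smooth metric and $\|1_D\|\leq1/2$, then
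\begin{equation}\label{eq_growth}
C^{-1}\leq\|\alpha\|^2/\|\alpha\|_0^2\leq C\,\bigl|\log\|1_D\|\bigr| .
\end{equation}
An isogeny respecting the $\Q$-polarizations induces an isometry of the extended Hodge bundles.

For a family of type $V_F$, let $E_\sigma\subset\omega$ be the subbundle on which $K$ acts through the fixed embedding and $F$ through $\sigma$. It has rank $n$, and $\omega$ is the orthogonal sum of the bundles $E_\sigma$ and $\qj^*E_\sigma$. The map $\qj^*$ multiplies $\|\cdot\|^2$ by a rational number. If $F=\Q$, we write $E$. If $A$ has type $V$, then $A\otimes\mathcal O_F$ has type $V_F$, and all its bundles $E_\sigma$ are isometric to $E$.

Let $c_l$, $s_l$, and $p_l$ be the elementary, complete, and power sum symmetric polynomials in the Chern roots $x_1,\dots,x_n$. The compact dual of $X$ is one of the two families of Lagrangians in a quadratic space of dimension $2n$. Its cohomology ring is
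\[
R_n:=\Q[c_1,\dots,c_n]/I,\qquad I:=(p_2,p_4,\dots,p_{2n-2},c_n).
\]
We grade $R_n$ by the degree of polynomials. Since $\sum_l s_lt^l=\sum_l c_lt^l/\prod_i(1-x_i^2t^2)$, we have $s_l=c_l$ in $R_n$, and
\begin{equation}\label{eq_sc}
s_n=c_n+\sum_{1\leq k\leq n/2}p_{2k}\,g_k
\end{equation}
with symmetric polynomials $g_k$. By the proportionality principle \cite{mumford}, the Chern form $f(\ov E_\sigma)$ vanishes for $f\in I$, and so does the class $f(E_\sigma)$ in $H^*(\ov W,\Q)$. Moreover, the Chern numbers of $S_F$ are a fixed non-zero multiple of those of its compact dual, whose cohomology is $\bigotimes_\sigma R_n$.

\subsection{The arithmetic volume}
We use the arithmetic Chow groups with log-log forms of \cite{bkk}, over a sufficiently large number field $\Bbbk$. The class $\wh f(\ov E)$ is obtained from the class for a smooth metric by adding a Bott--Chern form, which may be computed along the linear path between the two metrics on $E^\vee$.

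If $\deg f=\dim W+1$, we write $\wh f(\ov E)\cdot W$ for the arithmetic degree on $\ov W$, divided by $[\Bbbk:\Q]$ and by the degree of the cover used above. With this normalization, the class $a(\eta)$ of a closed form $\eta$ representing an algebraic zero-cycle has half the degree of that cycle. By the projection formula, $\wh f(\ov E)\cdot W$ is well defined up to $\equiv$. Any integral model gives a representative. Geometric Chern numbers are written $f(E)\cdot W$. Both notations extend by linearity and resolution of singularities to cycles on $S_F$. The geometric and arithmetic volumes are
\[
\vol(S):=c_1(\lambda)^d\cdot S,\qquad \wh\vol(S):=\wh c_1(\ov\lambda)^{d+1}\cdot S .
\]

\begin{lem}\label{lem_flat}
Let $\wh z$ be an arithmetic Chow class on $\ov W$ with vanishing curvature form.
\begin{enumerate}
\item[(a)] If $\wh y$ has complementary degree and underlying cycle $Y$, then $\wh z\,\wh y\cdot W\equiv\wh z\cdot Y$.
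\item[(b)] If the image of $\wh z$ in $\CH^*(\ov W)$ is zero, then $\wh z\cdot Y\equiv0$ for every homologically trivial cycle $Y$. This applies to $\wh z=\wh p_{2k}(\ov\omega)$ for $k\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Log-log forms compute the real Deligne cohomology of $\ov W$, see \cite[\S\S2--3]{bkk}. Hence $\wh z$ comes from the Gillet--Soul\'e group, where (a) is standard. In (b), we have $\wh z=a(\eta)$ with a closed form $\eta$. Finally, $p_{2k}(\omega)=0$ in $\CH^*(\ov W)$ by Esnault--Viehweg \cite[Theorem 1.1]{ev}.
\end{proof}

By the moving lemma, the cycle $Y$ in (a) can be chosen without components in the boundary.

\begin{prop}\label{prop_mr}
Let $A$ be a polarized abelian scheme over a smooth \emph{projective} variety $W$. Suppose that an abelian CM field $M\subset\Qb$ acts on $A$ up to isogeny, and that the Rosati involution induces complex conjugation. Let $\omega_\rho$, $\rho\in\Gal(M/\Q)$, be the eigenbundles. Then, for $l\geq1$ and every character $\phi$ of $\Gal(M/\Q)$ with $\phi(-1)=(-1)^l$, we have
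\[
\sum_\rho\phi(\rho)\,\wh p_l(\ov\omega_\rho)=-a\Bigl(l\,\kappa_l(\phi)\sum_\rho\phi(\rho)\,p_{l-1}(\omega_\rho)\Bigr)\quad\text{in }\wh\CH{}^l(W_\Bbbk)_{\Qb}.
\]
In particular, $p_l(\omega_\rho\oplus\omega_{\bar\rho}^\vee)=0$ in $\CH^l(W)$ for all $\rho$ and all $l\geq1$, and the corresponding Chern forms vanish.
\end{prop}
\begin{proof}
This is the theorem of Maillot and R\"ossler for abelian schemes \cite[\S6]{mr2}, written in terms of power sums. See also \cite{koehler} for the trivial character. The last sentence follows by Fourier inversion.
\end{proof}

\section{Positivity of the Hodge bundle}\label{sect_positivity}
Here we show that the Hodge bundle becomes arithmetically nef after a twist by $1/N$ times an ample bundle and a change of metrics of total size $O(\log N)$. We treat heights of points, finite places, and infinite places in turn.

\begin{lem}\label{lem_slope}
Let $A$ be a principally polarized abelian variety of dimension $g$ over $\Qb$, and let $h^+$ be the maximum of $1$ and its stable Faltings height. Give $\operatorname{Lie}A$ the lattice of a semi-abelian model and the metric of the polarization. Then every line $\ell\subset\operatorname{Lie}A$ has normalized degree
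\[
\wh\deg\,\ell\leq C\bigl(h^+/N+\log N\bigr)\qquad(N\geq2),
\]
where $C$ depends only on $g$.
\end{lem}
\begin{proof}
Let $L$ be a symmetric line bundle defining four times the polarization. It is very ample. Let $\mathcal F$ be the lattice of sections of a Moret-Bailly model of $(A,L^N)$, with the $L^2$-norm. By \cite[\S4.2]{bost}, it is semistable of slope at least $-h^+/2-C$.

Let $\mathcal F_i\subset\mathcal F$ consist of the sections that vanish to order at least $i$ along the formal subgroup $\exp(\ell)$. Since $L$ has sections of order $0$ and $1$, every order $0\leq i\leq N$ occurs in $\mathcal F$. For these $i$, the leading Taylor coefficient is a non-zero map of lines $\varphi_i\colon\mathcal F_i/\mathcal F_{i+1}\to\ell^{-i}$. The map $i!\,\varphi_i$ is integral, as it is the $i$-th power of an invariant derivation.

At a complex place, let $\varrho$ be the length of a shortest period. The unit ball of $\operatorname{Lie}A$ covers each point of $A$ at most $C(1+\varrho^{-2g})$ times. Cauchy's inequality and the mean value inequality for theta functions on this ball give $\log\|\varphi_i\|\leq C(N+\varrho^{-2})$. By Masser's matrix lemma (see \cite{autissier}), the average of $\varrho^{-2}$ over the complex embeddings is at most $Ch^+$. The slope of $\mathcal F/\mathcal F_{N+1}$ is at least that of $\mathcal F$, so
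\[
-h^+/2-C\leq-\tfrac N2\,\wh\deg\,\ell+N\log N+C(N+h^+).\qedhere
\]
\end{proof}

Projective bundles parametrize quotient lines, and $\xi$ denotes the tautological quotient.

\begin{lem}\label{lem_height}
Let $\mathcal G$ be a semi-abelian scheme over a projective variety $Z$. Let $h_\xi$ and $h_H\geq1$ be Weil heights on $\PP(\omega_{\mathcal G})$ for $\xi$ and for an ample bundle $H$. There is a constant $C$ such that $h_\xi+h_H/N\geq-C\log N$ at all algebraic points and for all $N\geq2$.
\end{lem}
\begin{proof}
By Noetherian induction, it suffices to prove this over a dense open subset of an alteration of $Z$. On a suitable such subset, ample heights for $Z$ and for the alteration bound each other linearly, and constant factors are absorbed by replacing $N$ with a multiple.

After an alteration, the maximal torus of the generic fibre is split and extends to a closed subtorus \cite[I.2.7, I.2.9]{fc}. We may also assume that the quotient is isogenous to a pull-back from $\ov{\mathcal A}$. So there is an exact sequence $0\to\omega'\to\omega_{\mathcal G}\to\mathcal O^r\to0$, where $\omega'$ belongs to a generically abelian family. A quotient line of $\omega_{\mathcal G,x}$ is either a quotient of $\mathcal O^r$, and then its height is bounded below, or it receives a non-zero map from $\omega'_x$. In the second case, apply Lemma \ref{lem_slope} to the dual line. By the first inequality in \eqref{eq_growth}, passing to smooth metrics can decrease heights only by a constant, and $h^+\leq Ch_H$.
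\end{proof}

We now fix the setting for Sections 3 to 5. Choose a self-dual $\Z$-lattice $\Lambda\subset V_F$, and let $\Gamma$ be the subgroup of its stabilizer acting trivially on $\Lambda/15\Lambda$. Then $S_F$ is finite over a Siegel variety. Let $\ov S_F$ be obtained from the normalization of a smooth projective $\ov{\mathcal A}$ in $S_F$ by a log resolution with centres in the boundary. Fix $\sigma$ and put
\[
\pi\colon P:=\PP(E_\sigma)\to\ov S_F,\qquad m:=2n-2 .
\]
We have $\pi_*\xi^{n-1+l}=s_l(E_\sigma)$. In $R_n$, the class $s_l$ vanishes for $l\geq n$, and $s_{n-1}\neq0$. Hence
\begin{equation}\label{eq_isotropic}
\xi^{m+1}=0\ \text{ in }H^*(P,\Q),\qquad \xi^m\ \text{ is not numerically trivial.}
\end{equation}

Choose a normal projective model $\mathcal P$ of $P$ over $\mathcal O_\Bbbk$ on which the map to $\PP(\omega)$ over the integral model of $\ov{\mathcal A}$ extends. Let $\Sigma\supset\{2,3,5\}$ be a finite set of primes outside of which $\mathcal P$ is smooth. Let $\ov H$ be an arithmetically ample line bundle on $\mathcal P$ with K\"ahler curvature form $\Omega$. We replace it by a large multiple whenever necessary.

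\begin{lem}\label{lem_finite}
For each prime $p$, there is a model $\mathcal P_p\to\mathcal P$ of $P$ and a vertical $\Q$-Cartier divisor $V_p$ on it with the following properties.
\begin{enumerate}
\item[(a)] We have $0\leq V_p\leq\frac2{p-1}\divi(p)$.
\item[(b)] On the fibres above $p$, the class $\xi-V_p$ is nef, and $(\xi-V_p)^{m+1}$ is numerically trivial.
\item[(c)] If $p\notin\Sigma$, then replacing $\xi$ by $\xi-V_p$ does not change the height of a homologically trivial $m$-dimensional cycle $Y$ on $P$.
\item[(d)] If $p\notin\Sigma$, then $p\xi+H$ is nef on the fibres above $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g$ be the relative dimension of $A$, and let $\mathcal P'$ be the normalization of $\mathcal P$ in the Galois cover trivializing $A[p^3]$. By \cite[\S1]{ps}, the Hodge--Tate map extends to a map $(\Z/p^3)^{2g}\to\omega/p^3$ on $\mathcal P'$. By Fargues' theorem, recalled there, the cokernel of its linearization at any $\mathcal O_{\C_p}$-valued point is killed by $p^{1/(p-1)}$ for odd $p$, and by $4$ for $p=2$.

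Write the submodule of $\xi/p^3$ generated by the image as $\mathcal I\xi/p^3\xi$, with an ideal $\mathcal I\ni p^3$. Let $\mathcal P''$ be the normalized blow-up of $\mathcal I$, and let $\mathcal P_p$ be its quotient by the Galois group. The exceptional divisor descends to a $\Q$-Cartier divisor $V_p$, which satisfies (a).

Local lifts of the $2g$ sections generate $\mathcal I\xi$ on $\mathcal P''$ and are well defined modulo $p\mathcal I\xi$. So they define a morphism from each fibre above $p$ to $\PP^{2g-1}$, under which $\mathcal O(1)$ pulls back to $\xi-V_p$. For (b), it remains to show that the image has dimension at most $m$.

Every closed point of the fibre is the reduction of a $\C_p$-point $x$ outside the boundary. Its image is the reduction of the linear form $T_pA_x\otimes\C_p\to\omega_x\to\xi_x$. The kernel of the first map is Lagrangian and $B_F$-stable. So the Weil pairing identifies this form with an eigenvector $v$ for $KF$ satisfying $\psi_F(v,\qj v)=0$. The eigenspace has dimension $2n$, and $\psi_F(v,\qj v)$ is a non-degenerate quadratic form on it. Thus the linear form lies on a quadric of dimension $m$. On each geometric component of the cover, the Tate modules with their $B_F$-action, pairing, and level structure are all isomorphic. Hence the image lies in the reduction of finitely many quadrics of dimension $m$. This proves (b).

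Let $p\notin\Sigma$. The change of height in (c) is given by the degrees of the operator
\[
\Xi:=V_p\sum_{a=0}^m\xi^a(\xi-V_p)^{m-a}
\]
on the closure of $Y$ in $\mathcal P_p$, at the places above $p$. On vertical cycles, $\Xi$ agrees with $\xi^{m+1}-(\xi-V_p)^{m+1}$, which has degree zero by (b), \eqref{eq_isotropic}, and smooth proper base change. We may therefore replace the closure of $Y$ by the refined pull-back of its closure in the smooth scheme $\mathcal P$, see \cite[\S20.2]{fulton}. By the projection formula, we obtain the intersection number, on the smooth fibre of $\mathcal P$, of the image of $\Xi\cap[\mathcal P_p]$ with the specialization of $Y$. This specialization is homologically trivial, so (c) follows.

Let $\mathcal H$ be the canonical extension of the first de Rham bundle. We may assume that $\mathcal H\otimes H$ is globally generated over $\mathcal O_\Bbbk[1/\Sigma]$. In characteristic $p$, the conjugate filtration extends to the toroidal boundary \cite[\S6]{gk} and gives a surjection $\mathcal H\to\omega^{(p)}$. So $\xi^p$ is a quotient of $\mathcal H$, which proves (d).
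\end{proof}

Let $P(\C)$ be the union of the complex fibres over all embeddings of $\Bbbk$. Choose a smooth metric on $E_\sigma$ below the Hodge metric, and let $\theta$ be the curvature of the induced metric $\|\cdot\|_0$ on $\xi$. The Hodge metric on $\xi$ is $\|\cdot\|_0^2e^{-u}$, where $u\leq0$ extends to a $\theta$-plurisubharmonic ($\theta$-psh) function on $P(\C)$.

\begin{lem}\label{lem_arch}
For $N\geq2$, there is a $(\theta+\Omega/N)$-psh function $v_N$ with
\[
u\leq v_N\leq\max(u,-\log N),\qquad |v_N|\leq C\log N .
\]
\end{lem}
\begin{proof}
We follow Demailly's construction \cite{demailly}. For $x\in P(\C)$, choose a function $\varphi_x\leq0$, smooth off $x$ and equal to $(\dim P)\log|z-x|^2$ on a coordinate ball of fixed radius. If $H$ is large, these can be chosen so that $\Omega+\mathrm{Ric}+\ddc\varphi_x$ dominates a fixed K\"ahler form, whose Ricci form we have denoted by $\mathrm{Ric}$.

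On the ball, take a section of $\xi^N\otimes H$ of norm $1$ at $x$ and at most $C^N$ everywhere, and multiply it by a cut-off function. By \eqref{eq_growth}, we have $\int e^{-Nu}\leq(CN)^N$. H\"ormander's estimate with the weight $e^{-Nu-\varphi_x}\geq1$ yields a global section $s$ with $\|s(x)\|=1$ and $\int\|s\|^2\leq(CN)^N$ for the smooth metric.

So if $(s_i)$ is an orthonormal basis of sections, then $b_N:=\frac1N\log\sum\|s_i\|^2$ is bounded below by $-\log(CN)$. It is bounded above by a constant, by the mean value inequality. Thus $|b_N|\leq C'\log N$, and we take $v_N:=\max\bigl(u,\,b_N-(C'+1)\log N\bigr)$.
\end{proof}

\section{Heights of homologically trivial cycles}
The aim of this section is to show that $\wh s_n(\ov E_\sigma)$ vanishes on homologically trivial cycles. We do not know whether $s_n(E_\sigma)$ is zero in the Chow group, so Lemma \ref{lem_flat}(b) does not apply.

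The Hodge metric on $\xi$ need not be log-singular, so we define heights for it by approximation. We may assume that $\Theta:=\theta+\Omega$ is K\"ahler. For a closed positive current $J$ of bidimension $(m,m)$ and a bounded $\Theta$-psh function $v$, put
\[
\mathcal E_J(v):=\sum_{a=0}^m\int v\,(\Theta+\ddc v)^a\wedge\Theta^{m-a}\wedge J .
\]
This energy is increasing in $v$. Let $Y$ be an $m$-dimensional subvariety not contained in the boundary. Then $\mathcal E_Y(v)$ has the same limit $\mathcal E_Y(u)$ along all sequences of such functions decreasing to $u$, see \cite[\S2]{begz}. This limit is finite: by \eqref{eq_growth}, the function $u$ is bounded below by a $\Theta$-psh function $-C\log(-\log\|1_D\|)-C$, whose curvature has Poincar\'e growth. By monotonicity, we also have $\mathcal E_Y(v_N)\to\mathcal E_Y(u)$.

Let $\ov\xi(v)$ be the bundle $\xi-\sum_{p\in\Sigma}V_p$ with the metric $\|\cdot\|_0^2e^{-v}$. Its height $\ov\xi(v)^{m+1}\cdot Y$ depends on $v$ through the energy formed with $\theta$ in place of $\Theta$. The energy formed with $\theta+s\Omega$ is a polynomial in $s$, and the convergence statements hold for every $s\geq1$. So they also hold for $s=0$, and we can define
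\[
h(Y):=\lim_{v\downarrow u}\ \ov\xi(v)^{m+1}\cdot Y=\lim_{N\to\infty}\ov\xi(v_N)^{m+1}\cdot Y .
\]

\begin{prop}\label{prop_rigid}
Let $Y$ be a homologically trivial $m$-dimensional cycle on $P$ without components in the boundary. Then $h(Y)=0$.
\end{prop}
\begin{proof}
Take a general complete intersection of dimension $m+1$ and high degree containing the support of $Y$. It is irreducible, and smooth at the generic points of $Y$. Let $T$ be a resolution of it. After clearing denominators, $Y$ is the image of a divisor $M=M_+-M_-$ on $T$, where $M_\pm$ are ample and effective and have no component over the boundary. Fix models and positive smooth metrics for $\mathcal O(M_\pm)$, and let $\ov M$ be the resulting Hermitian line bundle. All intersection numbers below are taken on $T$.

Let $\ov\xi_N$ be obtained from $\ov\xi(v_N)$ by also subtracting $V_p$ for all primes $p<N$ outside $\Sigma$. Since $\sum_{p<N}\log p/(p-1)=O(\log N)$, the logarithmic distances between the metrics of $\ov\xi_N$ and $\ov\xi(0)$ add up to $O(\log N)$ over all places. By Lemmas \ref{lem_finite} and \ref{lem_arch}, the bundle $\ov\xi_N+\ov H/N$ is semipositive at every place. In particular, $\xi$ is nef on $P$. By Lemma \ref{lem_height}, there is a constant $t_N=O(\log N)$ such that
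\[
\ov L:=\ov\xi_N+\ov H/N+t_N
\]
gives every point a non-negative height. Here adding $t_N$ means rescaling the metric. So $\ov L$ is nef. All arithmetic intersection numbers among $\ov L$, $\ov\xi_N$, $\ov H$, and $\ov M$ are $O(\log N)$, because at each place the curvatures are differences of semipositive ones of bounded degree.

Consider the symmetric form $q(\alpha,\beta):=\ov L{}^m\cdot\alpha\cdot\beta$. By the arithmetic Hodge index theorem \cite{yz}, it is negative semidefinite on the classes whose generic fibre has degree zero against $L^m$. The theorem applies to our bounded metric by decreasing approximation with smooth positive ones.

The class $\ov M$ has degree zero against $L^m$, since $Y$ is homologically trivial. So does $\ov L{}':=\ov L-a\ov H$ with $a:=L^{m+1}/(L^m\cdot H)$. By \eqref{eq_isotropic} and the nefness of $\xi$, we have $\xi^{m+1}=0$ and $\xi^m\cdot H>0$ on $T$. Hence $a=O(1/N)$. Since $q(\ov L,\ov L)\geq0$, we get
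\[
0\leq-q(\ov L{}',\ov L{}')\leq2a\,q(\ov L,\ov H)-a^2q(\ov H,\ov H)=O(\log N/N).
\]
The Cauchy--Schwarz inequality gives $q(\ov L{}',\ov M)=O(\log N/\sqrt N)$. Expanding this number, and noting that $t_N$ does not contribute because $Y$ is homologically trivial, we find
\begin{equation}\label{eq_limit}
\lim_{N\to\infty}\ov\xi{}_N^{\,m+1}\cdot\ov M=0 .
\end{equation}

We evaluate the left side with the canonical section of $\mathcal O(M)$. The vertical part of its divisor contributes nothing, by Lemma \ref{lem_finite}(b) at the modified primes and by \eqref{eq_isotropic} at the others. The horizontal part contributes $\ov\xi(v_N)^{m+1}\cdot Y$ by Lemma \ref{lem_finite}(c), and this tends to $h(Y)$. It remains to show that
\begin{equation}\label{eq_log}
\lim_{N\to\infty}\int_{T(\C)}\varphi\,(\theta+\ddc v_N)^{m+1}=0,\qquad\varphi:=\log\|1_{M_\pm}\|^2 .
\end{equation}

Write $\theta+\ddc v_N=c_1(\ov L)-\Omega/N$. This shows that the measure in \eqref{eq_log} has total variation $O(1/N)$, and that it is dominated by a constant times $\mu_N:=(\Theta+\ddc v_N)^{m+1}$. Put $\varphi_\eps:=\log(e^\varphi+\eps)$. Then \eqref{eq_log} holds for the bounded function $\varphi_\eps$. So it suffices to prove that $\limsup_N\int(\varphi_\eps-\varphi)\mu_N$ tends to $0$ with $\eps$.

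The forms $J_\eps:=c_1(\ov M_\pm)+\ddc\varphi_\eps$ are positive and converge weakly to $[M_\pm]$. Integration by parts gives
\[
\int(\varphi_\eps-\varphi)\mu_N=\int(\varphi_\eps-\varphi)\Theta^{m+1}+\mathcal E_{J_\eps}(v_N)-\mathcal E_{M_\pm}(v_N).
\]
Let $w\geq u$ be a smooth $\Theta$-psh function. For large $N$ we have $u\leq v_N\leq w$, so the last two terms together are at most $\mathcal E_{J_\eps}(w)-\mathcal E_{M_\pm}(u)$. As $\eps\to0$, the resulting bound tends to $\mathcal E_{M_\pm}(w)-\mathcal E_{M_\pm}(u)$. This is arbitrarily small, since $u$ is a decreasing limit of such functions $w$ by \cite{demailly}. Hence \eqref{eq_log} holds, and \eqref{eq_limit} gives $h(Y)=0$.
\end{proof}

\begin{thm}\label{thm_homological}
Let $Z$ be a cycle of dimension $n-1$ on $S_F$ whose closure is homologically trivial on $\ov S_F$. Then $\wh s_n(\ov E_\sigma)\cdot Z\equiv0$.
\end{thm}
\begin{proof}
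Let $Y$ be the pull-back to $P$ of the closure of $Z$. By Proposition \ref{prop_rigid}, it suffices to show that $h(Y)\equiv\wh s_n(\ov E_\sigma)\cdot Z$.

For every Hermitian bundle $\ov E$ of rank $n$, the identity $\pi_*c_1(\ov\xi)^{m+1}=s_n(\ov E)$ holds for forms \cite{mourougane}. So, for the smooth metric on $E_\sigma$, the classes $\pi_*\wh c_1(\ov\xi)^{m+1}$ and $\wh s_n$ have the same curvature and the same image in the Chow group. By Lemma \ref{lem_flat}(b), they agree on $Z$. The divisors $V_p$ with $p\in\Sigma$ change heights only by rational multiples of $\log p$.

Now pass to the Hodge metric along the linear path of metrics on $E_\sigma^\vee$. The induced weights on $\xi$ are $u_t:=\log(1-t+te^u)$. They are $\Theta$-psh, bounded for $t<1$, and decrease to $u$. Their Monge--Amp\`ere measures on $Y$ do not charge the boundary. Differentiating the energy, we get
\[
h(Y)-\ov\xi(0)^{m+1}\cdot Y=\frac{m+1}{2[\Bbbk:\Q]}\int_0^1\!\!\int_{Y(\C)}\dot u_t\,(\theta+\ddc u_t)^m\,\mathrm dt .
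\]
The integral converges absolutely, since $\dot u_t\leq0$ and $u$ has finite energy. Integrate first along the fibres of $\pi$ and over $t$. The identity of forms above, applied to the family of metrics, shows that the result is the Bott--Chern form of $s_n$ along the same path. Hence both sides of the desired congruence change by the same amount.
\end{proof}

\section{Moving a family away from the boundary}
In this section, we fix a family $A\to W$ of type $V$ with $\dim W=r\geq1$, and we compare it with compact cycles on $S_F$. We assume that $F$ satisfies the following conditions.
\begin{enumerate}
\item[(F1)] We have $[F:\Q]>2r$.
\item[(F2)] There is a prime $p$ at which $B$ and $G$ split and $F$ has local degree at least $(n+1)^d$.
\end{enumerate}
Both can be arranged by adjoining the real subfield of a large $p$-power cyclotomic field.

\begin{lem}\label{lem_cohomology}
The space $H^{2r}(\ov S_F,\Q)$ is spanned by polynomials in the Chern classes of the $E_\sigma$ and by Gysin images from the boundary components.
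\end{lem}
\begin{proof}
The Gysin images span the kernel of the restriction to $S_F$, see \cite[8.2.8]{deligne}. So we have to show that $H^{2r}(S_F)$ is spanned by invariant forms.

A rational boundary component is proper in every factor of $\prod_\sigma X$. Hence the Baily--Borel boundary has codimension at least $[F:\Q]>2r$, and $H^{2r}(S_F)$ agrees with the intersection cohomology of the Baily--Borel compactification. By Zucker's conjecture \cite{looijenga,ss} and \cite{bc}, this is the relative Lie algebra cohomology of the discrete spectrum of $\Gamma$. As $\Gamma$ is irreducible, a non-trivial irreducible representation in this spectrum is non-trivial on each factor $\SO^*(2n)$. By the K\"unneth formula, it has no cohomology in degrees below $[F:\Q]$.
\end{proof}

\begin{lem}\label{lem_isogeny}
For each $i\geq1$, there is an element $\gamma_i\in G(F)$ with the following property. For every totally isotropic $B$-subspace $U\subset V$, the image of $\gamma_i\Lambda$ in $V_F/U_F^\perp$ contains the image of $p^{-i}\Lambda$.
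\end{lem}
\begin{proof}
By Morita equivalence, $V\otimes\Q_p$ corresponds to a split quadratic space $V_0$ of dimension $2n$, and $U$ to an isotropic subspace $U_0$. By Witt's theorem, those $U_0$ that are Lagrangian are conjugate under $G(\Q)$. Smaller isotropic subspaces lie in Lagrangians of both families. So there is one family $\mathcal L'$ such that every $U_0$ lies in a member of $\mathcal L'(\Q_p)$.

Let $\mathcal L$ be the family whose general member is transversal to a given member of $\mathcal L'$. In a standard affine chart $\mathbb A^d\subset\mathcal L$, the failure of transversality to a member of $\mathcal L'(\Q_p)$ is the vanishing of a non-zero polynomial over $\Q_p$ of degree at most $n$. For $\mathfrak p\mid p$, let $\vartheta$ generate $F_{\mathfrak p}$ over $\Q_p$. By (F2), no such polynomial vanishes at the point with coordinates $\vartheta^{(n+1)^a}$, $0\leq a<d$. We take this point, together with a complementary Lagrangian, at each $\mathfrak p\mid p$.

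This gives a decomposition $V_F\otimes\Q_p=V^+\oplus V^-$ into isotropic submodules such that $V^+$ surjects onto $(V_F/U_F^\perp)\otimes\Q_p$ for all $U$. Since $\mathcal L'(\Q_p)$ is compact, there is an integer $c$, independent of $U$, such that the image of $\Lambda_p\cap V^+$ contains that of $p^c\Lambda_p$.

Let $t$ act as $p^{-2}$ on $V^+$ and as $p^2$ on $V^-$. It has trivial spinor norm. By strong approximation for the spin group, for each $a\geq1$ there is an element $\gamma\in G(F)$ such that $\gamma\Lambda$ equals $t^a\Lambda_p$ at $p$ and $\Lambda$ at all other primes. Any $a$ with $2a\geq i+c$ gives the claim.
\end{proof}

We say that an $r$-dimensional cycle $Z$ on $S_F$ \emph{matches} $W$ if its components are projective and if $Z$ and $W$ have the same Chern numbers for all polynomials in the Chern classes of the $E_\sigma$. On $W$, these are taken for the family $A\otimes\mathcal O_F$.

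\begin{prop}\label{prop_move}
Suppose that $Z$ matches $W$. Let $\wh z$ be $\wh p_{r+1}(\ov\omega)$ with $r$ odd, or $\wh s_n(\ov E_\sigma)$ with $r=n-1$. Then $\wh z\cdot W\equiv\wh z\cdot Z$.
\end{prop}
\begin{proof}
Fix an isomorphism $H_1(A_w(\C),\Q)\cong V$ and put $\gamma_0:=1$. Each lattice $\gamma_i\Lambda$ defines a family isogenous to $A\otimes\mathcal O_F$ on a finite cover of $W$. We obtain a morphism $f_i$ from a compactification of this cover to $\ov S_F$. Let $W_i$ be the image cycle, divided by the degree of the cover. By invariance under isogeny, $W_i$ has the same Chern numbers as $W$, and $\wh z\cdot W_i\equiv\wh z\cdot W$.

We claim that the homology classes $[W_i]$ converge to $[Z]$. The compactification $\ov{\mathcal A}$ is a normalized blow-up of the minimal one along the boundary \cite[V.5.8]{fc}. So $\ov S_F$ has an ample class $H_1=c\lambda-D_1$, where $D_1$ is effective with support equal to the boundary. By Lemma \ref{lem_cohomology}, it suffices to show that $D_1\cdot H_1^{r-1}\cdot W_i\to0$. Indeed, the pairing of $W_i$ with a Gysin class is the integral of a fixed smooth form over an effective cycle whose degree is at most this number.

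Work on a common cover on which $f_0$ and $f_i$ are defined, and consider a prime divisor in its boundary. The logarithm $\mathcal N$ of the local monodromy is a $B$-linear endomorphism of $V$ with isotropic image $U$ and kernel $U^\perp$. Up to sign, $b(x):=\psi_F(x,\mathcal Nx)$ is positive definite on $V_F/U_F^\perp$. Its restriction to the image of $\gamma_i\Lambda$ is the monodromy pairing for $f_i$.

The multiplicity of the prime divisor in $f_i^*D_1$ is comparable to the largest successive minimum of this pairing, with constants depending only on $\ov S_F$ and $D_1$. To see this, note that $D_1$ has the same support as the pull-back of the boundary of $\ov{\mathcal A}$. The multiplicity of the latter is a positive linear function on each cone of the decomposition, and there are finitely many cones modulo $\GL_g(\Z)$. The largest successive minimum is comparable to the minimum of the trace over all bases of $\Z^g$. This minimum is homogeneous, concave, and positive on the rays, so on each cone it lies between two positive linear functions.

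By Lemma \ref{lem_isogeny}, it follows that $f_i^*D_1\leq\eps_if_0^*D_1$ with $\eps_i=Cp^{-2i}$. The classes $f_i^*H_1$, $f_0^*H_1$, and $f_i^*\lambda=f_0^*\lambda$ are nef. Dividing intersection numbers by the degree of the cover, we get
\[
D_1\cdot H_1^{r-1}\cdot W_i\leq\eps_i\,f_0^*D_1\cdot(f_i^*H_1)^{r-1}\leq\eps_i\,c\lambda\cdot(f_i^*H_1)^{r-1}\leq\eps_i\,c^r\lambda^r\cdot W .
\]
This proves the claim.

The rational class $[Z]-[W_0]$ therefore lies in the real span of the rational classes $[W_i]-[W_0]$, and hence in their rational span. So some finite combination $Z-W_0-\sum a_i(W_i-W_0)$ with $a_i\in\Q$ is homologically trivial. Lemma \ref{lem_flat}(b) or Theorem \ref{thm_homological} completes the proof.
\end{proof}

\section{An explicit formula for the arithmetic volume}
It remains to find matching cycles on which our classes can be evaluated. This gives the formulas for arbitrary families, and the volume follows by a computation with symmetric functions.

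\begin{lem}\label{lem_compact}
Let $S'$ be a smooth connected Shimura variety with compact dual $\check X'$. Assume that $S'$ is compact, or that its Baily--Borel boundary has codimension greater than $2r$. Then every linear form on $H^{2r}(\check X',\Q)$ is given by the automorphic Chern numbers of an $r$-dimensional cycle on $S'$ with projective components.
\end{lem}
\begin{proof}
The ring $H^*(\check X',\Q)$ is generated by Chern classes of homogeneous bundles. In the compact case, the claim follows from Poincar\'e duality and proportionality. Otherwise, let $\lambda'$ be an ample automorphic line bundle. By the hard Lefschetz theorem, the linear form is $\alpha\mapsto\int\alpha\beta\lambda'^{\,\dim S'-2r}$ for some $\beta\in H^{2r}(\check X',\Q)$. A general complete intersection of dimension $2r$ in the Baily--Borel compactification misses the boundary. A multiple of its intersection with $\beta$ is the required cycle.
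\end{proof}

Choose an orthogonal basis $e_1,\dots,e_n$ of $V$. The elements $a_i:=\langle e_i,e_i\rangle$ are pure quaternions. Besides (F1) and (F2), we now assume that $F$ contains the real numbers $t_i:=\sqrt{a_i^2/\qi^2}$.

\begin{lem}\label{lem_unitary}
For each real place $\tau$ of $F$, there is a compact unitary Shimura variety $S_\tau$ mapping to $S_F$ with the following properties. The class $c_{n-1}(E_\tau)$ is non-zero on its compact dual, and every cycle $Z$ of dimension $n-1$ on $S_\tau$ satisfies
\begin{equation}\label{eq_euler}
\sum_\sigma\wh c_n(\ov E_\sigma)\cdot Z\equiv-\tfrac12\,\kappa_n(\chi)\sum_\sigma c_{n-1}(E_\sigma)\cdot Z .
\end{equation}
\end{lem}
\begin{proof}
Write $\langle x,y\rangle=\qi\,h(x,y)+s(x,y)\qj$, where $h$ and $s$ take values in $KF$. Then $h$ is Hermitian and $s$ is symmetric bilinear on the $2n$-dimensional $KF$-space $V_F$. By the Skolem--Noether theorem, $a_i$ is conjugate to $t_i\qi$ in $B_F$. So we may rescale the $e_i$ to achieve $\langle e_i,e_i\rangle\in F\qi$. Their $KF$-span is then a Lagrangian for $s$.

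Replacing one $e_i$ by $\qj e_i$ changes the family of this Lagrangian and the sign of $h(e_i,e_i)$. Fix a place $\tau'\neq\tau$. Among the $2^n$ Lagrangians so obtained, one is definite at $\tau'$. Since $n\geq3$, one in the same family is indefinite at $\tau$. The family is a rational variety over $KF$. By weak approximation, it contains a Lagrangian $L$ with both properties.

We have $V_F=L\oplus\qj L$. Let $S_\tau$ be a Shimura variety of sufficiently small level for the unitary group of $(L,h)$. It is compact, since $L$ is anisotropic. Over $S_\tau$, the universal family is isogenous to $A'\times\qj A'$, where $KF$ acts on $A'$. Let $\omega_\rho$ be the eigenbundles for $A'$. If $\rho$ extends $\sigma$ and the fixed embedding of $K$, then $E_\sigma=\omega_\rho\oplus\omega_{\bar\rho}$, isometrically up to a rational factor on the second summand. Let $b_\sigma$ be the rank of $\omega_{\bar\rho}$.

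Let $c\in F^\times$ be the determinant of $h$ in a basis of $L$. Computing the discriminant in this basis gives $\sqrt\delta=\pm\qi^nc/\nu$. Here $\nu$ is the reduced norm of the change of basis, so it is totally positive. The sign of $\sigma(c)$ is $(-1)^{b_\sigma}$, up to a sign independent of $\sigma$. Hence $\chi$ is a character of $\Gal(KF/\Q)$, and $(-1)^{b_\sigma+n-1}=\epsilon\chi(\rho)$ with a constant $\epsilon=\pm1$.

Put $\mathcal H_\rho:=\omega_\rho\oplus\omega_{\bar\rho}^\vee$. Newton's identity gives the following equality of polynomials in the Chern roots:
\[
c_n(E_\sigma)=(-1)^{b_\sigma}c_n(\mathcal H_\rho)=\frac\epsilon n\bigl(\chi(\rho)p_n(\omega_\rho)+\chi(\bar\rho)p_n(\omega_{\bar\rho})\bigr)+\dotsb .
\]
The omitted terms are products of at least two classes $p_l(\mathcal H_\rho)$. By Proposition \ref{prop_mr} and Lemma \ref{lem_flat}(a), their arithmetic degrees vanish. Their images under the derivation $\sum_i\partial/\partial x_i$ vanish in cohomology. Therefore
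\[
\sum_\sigma\wh c_n(\ov E_\sigma)\cdot Z\equiv\frac\epsilon n\sum_\rho\chi(\rho)\,\wh p_n(\ov\omega_\rho)\cdot Z,\qquad
\sum_\sigma c_{n-1}(E_\sigma)\cdot Z=\epsilon\sum_\rho\chi(\rho)\,p_{n-1}(\omega_\rho)\cdot Z,
\]
where $\rho$ now runs through $\Gal(KF/\Q)$. Proposition \ref{prop_mr} gives \eqref{eq_euler}.

For $\rho$ above $\tau$, the same identity shows that $c_{n-1}(E_\tau)=\pm2p_{n-1}(\omega_\rho)$ on the Grassmannian at $\tau$. Since $0<b_\tau<n$, exactly one hook of size $n-1$ fits into the $b_\tau\times(n-b_\tau)$ rectangle. Up to sign, $p_{n-1}(\omega_\rho)$ is the Schubert class of this hook, so it is non-zero.
\end{proof}

\begin{thm}\label{thm_families}
Let $A\to W$ be any family of type $V$, with $n\geq3$.
\begin{enumerate}
\item[(a)] If $\dim W=2k-1$, then $\wh p_{2k}(\ov E)\cdot W\equiv-k\,\kappa_{2k}\;p_{2k-1}(E)\cdot W$.
\item[(b)] If $\dim W=n-1$, then $\wh c_n(\ov E)\cdot W\equiv-\frac12\kappa_n(\chi)\;c_{n-1}(E)\cdot W$.
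\end{enumerate}
\end{thm}
\begin{proof}
For (a), Lemma \ref{lem_compact} provides a cycle $Z$ on $S_F$ that matches $W$. On $Z$, the formula for $\wh p_{2k}(\ov\omega)$ is Proposition \ref{prop_mr} with $M=KF$ and the trivial character. Proposition \ref{prop_move} transfers it to $W$, where $\omega$ is a sum of copies of $E$.

For (b), write $V=V'\perp V''$ with $V''$ of rank $1$. Let $S'$ be a moduli space for $V'_F$ that maps to $S_F$. Over $S'$, we have $E_\sigma=E_\sigma'\oplus E_\sigma''$ with a constant line $E''_\sigma$, and the form $c_{n-1}(\ov E{}'_\sigma)$ vanishes. By Lemma \ref{lem_flat}(a), both sides of \eqref{eq_euler} vanish for cycles on $S'$.

We claim that some combination $Z$ of projective cycles on $S'$ and on the $S_\tau$ matches $W$. By (F1), Lemma \ref{lem_compact} applies to all these varieties. So it suffices to show that a class $\alpha\in\bigotimes_\sigma R_n$ of degree $n-1$ is zero if it vanishes on their compact duals. We have $R_{n-1}=R_n/(c_{n-1})$. Vanishing for $S'$ therefore means that $\alpha=\sum_\sigma\alpha_\sigma c_{n-1}(E_\sigma)$ with $\alpha_\sigma\in\Q$. The compact dual of $S_\tau$ is a product over the real places, so vanishing on it gives $\alpha_\tau=0$. This proves the claim.

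The cycle $Z$ satisfies \eqref{eq_euler}, and Proposition \ref{prop_move} gives
\begin{equation}\label{eq_sn}
\wh s_n(\ov E_\sigma)\cdot Z\equiv\wh s_n(\ov E)\cdot W\qquad\text{for all }\sigma .
\end{equation}
It remains to compare the terms $p_{2k}g_k$ in \eqref{eq_sc}. Represent $g_k(E_\sigma)\cap Z$ by a cycle $Z'$ supported on $Z$. As $Z$ matches $W$, the number $p_{2k-1}(E_\tau)\cdot Z'=(p_{2k-1}g_k)(E)\cdot W$ is independent of $\tau$. Apply Proposition \ref{prop_mr} to $Z'$, with $M=KF$ and all characters of $\Gal(F/\Q)$. The right side has degree zero for the non-trivial characters. By Fourier inversion and Lemma \ref{lem_flat}(a),
\[
\wh{p_{2k}g_k}(\ov E_\sigma)\cdot Z\equiv\wh p_{2k}(\ov E_\sigma)\cdot Z'\equiv-k\,\kappa_{2k}\,(p_{2k-1}g_k)(E)\cdot W .
\]
By part (a) and Lemma \ref{lem_flat}(a), this is also the value of $\wh{p_{2k}g_k}(\ov E)\cdot W$. Hence \eqref{eq_sn} holds with $c_n$ in place of $s_n$. Summing over $\sigma$ and using \eqref{eq_euler}, we obtain (b).
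\end{proof}

For $\nu\in\Z^n$, put $\Phi(\nu):=\prod_{i<j}(\nu_i-\nu_j)/\prod_i\nu_i!$, and let $\Phi(\nu):=0$ if some entry is negative. Let $\eps_1,\dots,\eps_n$ be the standard basis of $\Z^n$, let $\mu:=(2n-2,\dots,2,0)$, and set
\[
w_k:=\frac2{\Phi(\mu)}\sum_{i,j=1}^n\Phi\bigl(\mu+2k\eps_i-(2k-1)\eps_j\bigr)\qquad(1\leq k\leq n-1).
\]
For $n=3,4,5$, these weights are $(1,1)$, $\frac17(8,5,8)$, and $\frac1{33}(44,19,28,41)$. They play the role of the eigenweights of \cite{fyz}, which are expressed by characters of symmetric groups in \cite{feng}.

\begin{mthm}\label{thm_main}
Let $V$ be a skew-Hermitian space of rank $n\geq3$ over a definite quaternion algebra over $\Q$, and let $S=\Gamma\backslash X$ for a neat congruence subgroup $\Gamma\subset G(\Q)$. Every homogeneous symmetric polynomial $f$ of degree $d+1$ can be written as $f=c_nf_0+\sum_{k=1}^{n-1}p_{2k}f_k$ with homogeneous symmetric $f_k$, and then
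\[
\wh f(\ov E)\cdot S\equiv-\tfrac12\,\kappa_n(\chi)\,(c_{n-1}f_0)(E)\cdot S-\sum_{k=1}^{n-1}k\,\kappa_{2k}\,(p_{2k-1}f_k)(E)\cdot S .
\]
In particular, the arithmetic volume of $S$ is
\[
\wh\vol(S)\equiv-(d+1)\vol(S)\Bigl(\kappa_n(\chi)+\sum_{k=1}^{n-1}w_k\,\kappa_{2k}\Bigr).
\]
\end{mthm}
\begin{proof}
The ring $R_n$ vanishes in degree $d+1$, so $f\in I$. The first formula follows from Lemma \ref{lem_flat}(a) and Theorem \ref{thm_families}, applied to the components of cycles representing the classes $f_k(E)$.

Now let $f=c_1^{d+1}$. We evaluate the Chern numbers with the push-forward operator of the compact dual, as in \cite{pr}. Write $A_\nu:=\det(x_i^{\nu_j})$ and $\Delta:=\prod_{i<j}(x_i-x_j)$, so that $A_\mu/\Delta=\prod_{i<j}(x_i+x_j)$. For a symmetric polynomial $g$, let $\Pi(g)$ be the sum of $g\Delta/A_\mu$ over all even sign changes of the variables. Then
\[
\Pi(g)=2^{n-1}\sum_\nu[x^\nu](g\Delta)\,\frac{A_\nu}{A_\mu},
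\]
where $[x^\nu]$ takes a coefficient and $\nu$ runs through the strictly decreasing sequences of non-negative integers that are all even or all odd. The operator $\Pi$ lowers degrees by $d$. It takes values in the polynomial ring $\Q[p_2,\dots,p_{2n-2},c_n]$ and is linear over this ring. In degree $d$, it is therefore proportional to $g\mapsto g(E)\cdot S$. Frobenius' formula reads $[x^\nu](c_1^l\Delta)=l!\,\Phi(\nu)$ for $\sum\nu_i=l+d$. In particular,
\[
\Pi(c_1^d)=2^{n-1}d!\,\Phi(\mu).
\]

By linearity, $\Pi(c_{n-1}f_0)$ is the coefficient of the generator $c_n$ in $\Pi(c_{n-1}f)$. Only $\nu=\mu+(1,\dots,1)$ contributes to it. Hence
\[
\Pi(c_{n-1}f_0)=2^{n-1}(d+1)!\sum_j\Phi(\mu+\eps_j)=(d+1)\,\Pi(c_1^d).
\]
The last step is the branching rule for inducing the representation of the symmetric group with shape $(n-1,\dots,1)$, whose dimension is $d!\,\Phi(\mu)$, from $d$ to $d+1$ letters.

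Likewise, $\Pi(p_{2k-1}f_k)$ is the coefficient of the generator $p_{2k}$ in $\Pi(p_{2k-1}f)$. Only even $\nu$ contribute, and for these $A_\nu/A_\mu$ is a Schur polynomial of degree $k<n$ in the $x_i^2$. By the Frobenius character formula, the coefficient of $p_{2k}$ in it is $1/k$ times the coefficient of $A_\nu$ in $p_{2k}A_\mu=\sum_iA_{\mu+2k\eps_i}$. Hence
\[
k\,\Pi(p_{2k-1}f_k)=2^{n-1}\sum_i[x^{\mu+2k\eps_i}]\bigl(p_{2k-1}c_1^{d+1}\Delta\bigr)=\frac{d+1}2\,w_k\,\Pi(c_1^d).
\]

Substituting these values in the first formula gives
\[
\wh c_1(\ov E)^{d+1}\cdot S\equiv-\frac{d+1}2\Bigl(\kappa_n(\chi)+\sum_{k=1}^{n-1}w_k\kappa_{2k}\Bigr)\,c_1(E)^d\cdot S .
\]
Since $\ov\lambda$ is isometric to $(\det\ov E)^{\otimes2}$ up to a rational factor in $\|\cdot\|^2$, multiplication by $2^{d+1}$ gives the volume formula.
\end{proof}

\end{document}
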